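\documentclass[reqno]{amsart}
\usepackage{amssymb, cite}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\bH}{\overline H}
\newcommand{\lap}{\lessapprox}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Heat equation with unbounded density]{Heat equation with unbounded density: the sharp threshold for null controllability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $\rho y_t-\Delta y=1_\omega h$ in dimension $n\ge3$ with a density $\rho>0$ that has no regularity. If $\rho\in L^p$ for some $p>n-1$, then the equation is null controllable in any time from any open set. This holds in a ball or a box, and in every smooth bounded domain provided $\rho$ is bounded near the boundary. For $p=n-1$ the statement is false, the obstruction being a mass concentrated near a closed curve. The proof rests on a three-ball inequality for potentials in $L^p$, $n-1\le p\le n$, with the optimal power $p/(2p-n+1)$ of the norm of the potential. The Carleman weight is built from a solution of the $(n-1)$-Hessian equation.
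\end{abstract}

\maketitle

\section{Introduction and Statement of Problem}

The temperature of a body with smoothly varying thermal properties can be brought to zero, in an arbitrarily short time, by a source acting on an arbitrarily small part of the body. This is the theorem of Lebeau and Robbiano \cite{LR} and Fursikov and Imanuvilov \cite{FI}. The coefficients that describe composite media are not smooth, and it has long been asked whether the theorem survives for measurable coefficients (see e.g. the survey \cite{Z}).

In dimension one the answer is positive. L\'opez and Zuazua \cite{LZ} treated rapidly oscillating densities, and Alessandrini and Escauriaza \cite{AE} treated arbitrary measurable coefficients bounded above and below. In higher dimensions the known results require some regularity or structure. We mention \cite{BM} for Lipschitz coefficients, \cite{LRR} for jumps across smooth interfaces, \cite{EIMO} for rough conductivities subject to a multiplier condition, and \cite{Te} for oscillating densities with an additional control. Unbounded zero order terms were considered in \cite{LT}. As far as we know, the case of a general measurable density has remained open even if the conductivity is constant and the density lies between two positive constants. The usual Carleman estimates differentiate the density, both for the parabolic operator and for the elliptic operator $\rho\partial_s^2+\Delta$ of the Lebeau--Robbiano method.

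In this paper we determine the Lebesgue classes of densities for which null controllability holds. Let $\Omega$ be a bounded domain in $\R^n$, $n\ge3$, and let $\omega\subset\Omega$ be a non-empty open set. Assume that $\rho>0$ almost everywhere and $\rho\in L^p(\Omega)$ for some $p>n/2$. Let us consider the problem
\begin{equation}\label{Heat}
\rho\,y_t-\Delta y=1_\omega h\ \text{ in }(0,T)\times\Omega,\qquad y=0\ \text{ on }(0,T)\times\partial\Omega,\qquad y(0)=y_0 .
\end{equation}
We write $\|\cdot\|_E$ for the norm of $L^2(E)$ and $\|\cdot\|_\rho$ for that of $L^2(\Omega,\rho\,dx)$. The space $H^1_0(\Omega)$ is compactly and densely embedded in the latter space. Hence the Dirichlet form defines a positive self-adjoint operator $\cL=-\rho^{-1}\Delta$ with discrete spectrum. Problem \eqref{Heat} is \emph{null controllable in time} $T$ if for each $y_0\in L^2(\Omega,\rho\,dx)$ there is $h\in L^2((0,T)\times\omega)$ such that $y(T)=0$. By the standard duality, this means that
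\begin{equation}\label{Obs}
\|e^{-T\cL}f\|_\rho^2\le\cC(T)^2\int_0^T\|e^{-t\cL}f\|_\omega^2\,dt\qquad\text{for all }f
\end{equation}
with a finite constant. The least constant $\cC(T)$ is the cost of control.

The eigenfunctions of $\cL$ solve a Schr\"odinger equation with the potential $\lambda\rho$. The problem is therefore connected with the three-ball inequality
\begin{equation}\label{TB}
\|u\|_{B_2}\le C\exp\big(C\|V\|_{L^p(B_4)}^{\gamma}\big)\,\|u\|_{B_1}^{\alpha}\|u\|_{B_4}^{1-\alpha}
\end{equation}
for solutions of $|\Delta u|\le V|u|$, where $B_R=\{|x|<R\}$. Dissipation can compensate the exponential factor only if $\gamma<1$. For $p=\infty$ the exponent $\gamma=2/3$ is optimal, by Meshkov's example \cite{Me}. For finite $p$ the best published exponents are those of \cite{D,DET,CET,LT}. They are less than $1$ only for $p>(3n-2)/2$, and for $p\le n$ they equal $\frac{4np}{(3n+2)(2p-n)}$. Their optimality is posed as an open question in \cite{CET,LT}.

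In Sec.~\ref{SecWeight} and \ref{SecCarl} we prove \eqref{TB} for $n-1\le p\le n$, up to a logarithmic factor in the exponential, with
\begin{equation}\label{Gamma}
\gamma=\frac{p}{2p-n+1}
\end{equation}
(Theorem~\ref{ThmTB}). For $n=3$ this replaces $24/11$ by $1$ at $p=2$, and $12/11$ by $3/4$ at $p=3$. Carleman weights adapted to the solution or to the coefficients go back to Wolff \cite{W} and Koch and Tataru \cite{KT}. Our weight is obtained by solving a fully nonlinear equation with $V^p$ in the right-hand side.

In Sec.~\ref{SecPos} we apply the inequality to the whole chain $f,\cL f,\cL^2f,\dots$, which solves a triangular elliptic system. It follows that \eqref{Heat} is null controllable in any time if $p>n-1$, and that for $n-1<p\le n$
\begin{equation*}
\log\cC(T)\le T^{-p/(p-n+1)+o(1)}\quad\text{as }T\to0
\end{equation*}
(Theorem~\ref{ThmPos}). Here $\Omega$ is a ball or a box, or else $\Omega$ is smooth and $\rho$ is bounded near $\partial\Omega$. In Sec.~\ref{SecRing} we concentrate mass near a circle. This shows that neither \eqref{Gamma} nor the exponent of the cost can be improved, and that controllability can fail in every domain if $p<n-1$. In Sec.~\ref{SecEnd} we give a counterexample for $p=n-1$ (Theorem~\ref{ThmEnd}). Thus the condition $\rho\in L^p$ guarantees null controllability exactly when $p>n-1$.

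\section{Construction of the weight function}\label{SecWeight}

In this section and the next one, $n-1\le p\le n$ and $\theta=p-n+1\in[0,1]$. The parameter $\tau$ is sufficiently large, $\ell=\log\tau$, and positive constants $c$, $C$ depend on $n$ and $p$ only. The notation $X\lap Y$ means $X\le\ell^CY$. We fix a function $V\ge0$ that vanishes outside $B_2$ and satisfies
\begin{equation}\label{Vsmall}
\int V^p\,dx\le\ell^{-2}\tau^{p+\theta}.
\end{equation}

\subsection{The cone of admissible Hessians}
Let $\Gamma$ be the set of real symmetric matrices for which the first $n-1$ elementary symmetric functions of the eigenvalues $\lambda_1\le\dots\le\lambda_n$ are positive. We denote the $(n-1)$-th function by $\sigma$. The following facts are classical \cite{CNS}. The set $\Gamma$ is an open convex cone, it is stable under addition of non-negative matrices, and $\lambda_1+\lambda_2>0$ on it. The function $\sigma^{1/(n-1)}$ is increasing and concave on $\Gamma$, hence superadditive. If $g$ is smooth and positive in a closed ball, then the equation $\sigma(\nabla^2z)=g$ has a unique solution that is smooth in this ball, vanishes on the boundary and has $\nabla^2z\in\Gamma$. The comparison principle holds for functions with Hessians in $\Gamma$.

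Let $\tr_\Pi H$ be the trace of the quadratic form $H$ on a two-dimensional plane $\Pi$. We set $\mu=\lambda_1+\lambda_2=\min_\Pi\tr_\Pi H$ and call $H$ \emph{$2$-convex} if $\mu\ge0$. The operator norm of a $2$-convex matrix does not exceed its trace. Denoting orthonormal eigenvectors of $H$ by $e_i$, we also set
\begin{equation*}
N(H)=\mu I+\sum_{i\ge3}\lambda_i\,e_i\otimes e_i .
\end{equation*}

\begin{lem}\label{LemCone}
Let $H\in\Gamma$. Then

\textit{(i)} $\lambda_2^2\le2\mu\lambda_3$ and $\sigma(H)\le C\mu\lambda_3\cdots\lambda_n$;

\textit{(ii)} $\tr_\Pi N(H)\le10\tr_\Pi H$ for every plane $\Pi$;

\textit{(iii)} $\tr(MH)\ge0$ for every symmetric matrix $M$ with eigenvalues $s_i^2$, where $s_1\ge\dots\ge s_n\ge0$ and $s_1\le s_2+\dots+s_n$.
\end{lem}

\begin{proof}
The inequality $\sigma(H)>0$ reads
\begin{equation}\label{Harm}
-\lambda_1\sum_{i\ge2}\lambda_i^{-1}<1 .
\end{equation}
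If $\lambda_1\ge-\lambda_2/2$, then $\mu\ge\lambda_2/2$. Otherwise \eqref{Harm} gives $\mu/\lambda_2>|\lambda_1|/\lambda_3\ge\lambda_2/(2\lambda_3)$. This proves the first inequality in (i). The second one holds because $\sigma(H)-\mu\lambda_3\cdots\lambda_n$ is a sum of products containing $\lambda_1\lambda_2$, and $\lambda_1\lambda_2\le\mu\lambda_3$.

By \eqref{Harm}, $\lambda_1\ge-\lambda_3/2$. Since also $\mu\le2\lambda_3$, the sum of any two eigenvalues of $H-N(H)/10$ is non-negative, which is (ii).

Finally, $\tr(MH)\ge\sum s_i^2\lambda_i$. If $\lambda_1<0$, then the Cauchy inequality and \eqref{Harm} yield $|\lambda_1|s_1^2\le|\lambda_1|(\sum_{i\ge2}s_i)^2\le\sum_{i\ge2}s_i^2\lambda_i$.
\end{proof}

\subsection{The Hessian equation}
We need to know that only a small part of the Hessian measure is carried by the set where the gradient is small. A bound for the maximum as in the next lemma is well known \cite{TW}. A count of critical points similar to the one below was used in the plane by Jones and Wolff \cite{JW}.

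\begin{lem}\label{LemMorse}
Let $z\in C^\infty(\overline B_5)$, $z=0$ on $\partial B_5$ and $\nabla^2z\in\Gamma$ in $\overline B_5$. Then
\begin{equation*}
\max|z|+\int_{B_5}|\nabla z|^{2-n}\sigma(\nabla^2z)\,dx\le C\Big(\int_{B_5}\sigma(\nabla^2z)\,dx\Big)^{1/(n-1)}.
\end{equation*}
\end{lem}

\begin{proof}
The function $z$ is strictly subharmonic, so $z<0$ in $B_5$ and $\nabla z\ne0$ on $\partial B_5$. By a small compactly supported perturbation and Fatou's lemma, we may assume that $z$ is a Morse function. Put $H=\nabla^2z$ and $Y=\partial\sigma/\partial H$. The matrices $Y$ and $\cof H$ are divergence free, $\tr(YH)=(n-1)\sigma$ and $HY=\sigma I-\cof H$. Therefore
\begin{equation}\label{Div}
\dv\big(|\nabla z|^{2-n}Y\nabla z\big)=|\nabla z|^{2-n}\sigma+(n-2)X\cdot\nabla z,\qquad X=\frac{(\cof H)\nabla z}{|\nabla z|^{n}} .
\end{equation}
The distribution $\dv X$ is the sum of the masses $|S^{n-1}|\operatorname{sign}\det H$ at the critical points. All these points have index $0$ or $1$, since $\lambda_2>0$. If $\chi(t)$ is the Euler characteristic of $\{z\le t\}$, we obtain
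\begin{equation*}
\int_{B_5}X\cdot\nabla z\,dx=|S^{n-1}|\sum_{\nabla z(x)=0}|z(x)|\operatorname{sign}\det H(x)=|S^{n-1}|\int_{\min z}^0\chi(t)\,dt .
\end{equation*}
For a regular value $t$ the set $\{z\le t\}$ has the homotopy type of a graph. The ball is obtained from it by attaching cells of dimensions $0$ and $1$, so this graph has no cycles and $\chi(t)\ge1$. The last integral is thus at least $\max|z|$.

On $\partial B_5$ the normal component of $Y\nabla z$ equals $(n-1)5^{2-n}|\nabla z|^{n-1}$. Integrating \eqref{Div}, we bound the left-hand side of the required inequality by $C\int_{\partial B_5}|\nabla z|$. Integrating $\dv(Y\nabla z)=(n-1)\sigma$, we get $\int_{\partial B_5}|\nabla z|^{n-1}=5^{n-2}\int_{B_5}\sigma$. It remains to use H\"older's inequality.
\end{proof}

Let $\eta\ge0$ be a mollifier supported in $B_1$ and positive in $\overline B_{1/2}$, and let $\eta_\delta=\delta^{-n}\eta(\cdot/\delta)$. We define $F=\sum_iV^p*\eta_{2^{-i}}$, where the sum is over $\tau^{-3}\le2^{-i}\le1/2$. This function is smooth, it is supported in $\overline B_{5/2}$, and $\int F\le C\ell^{-1}\tau^{n-1+2\theta}$. Moreover,
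\begin{equation}\label{Fbelow}
F\ge cr^{-n}\int_{B(x,r)}V^p\quad\text{in }B(x,r),\qquad\tau^{-3}\le r\le1/16 .
\end{equation}

\begin{lem}\label{LemRough}
There exist $\delta\in(0,\tau^{-3})$ and $w\in C^\infty(\R^n)$, equal to $(4\tau+1)|x|^2-39\tau$ outside $B_5$, such that $|w|\le C\tau$ in $B_5$, $|w-\tau|x|^2|\le\tau/40$ in $B_3$, and
\begin{equation}\label{Rough}
\nabla^2w-2I\in\Gamma,\qquad\Delta w\ge c\tau,\qquad\sigma(\nabla^2w)\ge cF\,(1+|\nabla w*\eta_\delta|^2)^{-\theta}\quad\text{in }\R^n .
\end{equation}
\end{lem}

\begin{proof}
Let $q=\tau(|x|^2-25)$, so that $\sigma(\nabla^2q)=n(2\tau)^{n-1}$. Given $z\in C(\overline B_5)$, we solve
\begin{equation*}
\sigma(\nabla^2z')=n(2\tau)^{n-1}+g,\qquad g=F\,(1+|z*\nabla\eta_\delta|^2)^{-\theta},\qquad z'|_{\partial B_5}=0 .
\end{equation*}
By comparison and superadditivity, the solutions corresponding to $g_1$ and $g_2$ differ by at most $C\max|g_1-g_2|^{1/(n-1)}$. Hence the map $z\mapsto z'$ is continuous and compact. Its range is bounded uniformly in $\delta$, because $0\le g\le F$. By Schauder's theorem it has a fixed point $z$.

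The quantity $\int_{B_4}|\nabla^2z|\le\int_{B_4}\Delta z\le C\max|z|$ is bounded uniformly in $\delta$. We can therefore take $\delta$ so small that $g$ differs from $F(1+|\nabla z|^2)^{-\theta}$ by at most $1$ in $L^1$. Put $\mathfrak m=\tau^{1-n}\int g$. Let us split this integral according to whether $|\nabla z|<\eps\tau$ or not, and apply Lemma~\ref{LemMorse} to the first part. We get
\begin{equation*}
\mathfrak m\le C\eps^{n-2}(1+\mathfrak m)^{1/(n-1)}+C\eps^{-2\theta}\ell^{-1}+\tau^{1-n}
\end{equation*}
for every $\eps>0$. Consequently $\mathfrak m\to0$ as $\tau\to\infty$, uniformly in $V$.

Let $z_1$ solve $\sigma(\nabla^2z_1)=1+g$ with zero boundary values. Then $q+z_1\le z\le q$, and $\max|z_1|=o(\tau)$ by Lemma~\ref{LemMorse}. Choose a smooth convex function $b$ such that $b(t)=|t|$ for $|t|\ge1$. With $\tilde q=4\tau(|x|^2-16)$, we set
\begin{equation*}
w=\tfrac12\big(z+\tilde q+b(z-\tilde q)\big)+25\tau+|x|^2 .
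\end{equation*}
The first term equals $z$ near $\overline B_3$ and $\tilde q$ near $\partial B_5$, and we continue it by $\tilde q$. Its Hessian is a convex combination of $\nabla^2z$ and $\nabla^2\tilde q$ plus a non-negative matrix. Since $(\Delta z)^{n-1}\ge c\,\sigma(\nabla^2z)\ge c\tau^{n-1}$, all the assertions follow.
\end{proof}

\subsection{Smoothing at a variable scale}
We have no useful bounds for the higher derivatives of $w$, and the right scale of smoothing depends on the point. We use a real analogue of Kiselman's construction for plurisubharmonic functions \cite{Ki}. Set
\begin{equation*}
W(\cdot,t)=e^{t\Delta}w,\qquad f=\Delta W=\partial_tW,\qquad f_\Pi=\tr_\Pi\nabla^2W .
\end{equation*}
Then $\nabla^2W\in\Gamma$, $f\ge c\tau$ and $f_\Pi\ge4$. Let $\nabla_\Pi$ be the projection of the gradient onto $\Pi$.

\begin{lem}\label{LemHarnack}
For every plane $\Pi$ and $t>0$ we have $|\nabla_\Pi f|^2\le f_\Pi\big(\Delta f+\frac3{4t}f\big)$.
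\end{lem}

\begin{proof}
Only the inclusion $\nabla^2w\in\Gamma$ is used. So we may assume that $2t=1$, that $\Pi$ is spanned by the coordinate vectors $e_1,e_2$, and that $\partial_2f=0$ at the given point $x$. Put $\kappa=1/(n-1)$, $R_{ij}y=y_ie_j-y_je_i$ and
\begin{equation*}
M(y)=(e_1+y)^{\otimes2}+(e_2+\kappa R_{12}y)^{\otimes2}+\kappa^2\sum_{i<j,\ j\ge3}(R_{ij}y)^{\otimes2}.
\end{equation*}

We claim that $M(y)$ satisfies the hypothesis of Lemma~\ref{LemCone}(iii). Since $\sum_{i<j}(R_{ij}y)^{\otimes2}=|y|^2I-y\otimes y$, we can rotate $\Pi^\perp$ and suppose that $y\in\R^3$. Then $M(y)=JJ^\top\oplus\kappa^2|y|^2I_{n-3}$, where $J$ is the $3\times4$ matrix with the columns $e_1+y$, $e_2+\kappa R_{12}y$, $\kappa R_{13}y$, $\kappa R_{23}y$. Let $J_0$ be the same matrix with the first column replaced by $e_1+2\kappa y$. With $a=\kappa y$ we have
\begin{equation*}
J_0J_0^\top=\begin{pmatrix}1+4a_1&a_2&2a_3\\a_2&1+2a_1&0\\2a_3&0&0\end{pmatrix}+|a|^2I+3\,a\otimes a .
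\end{equation*}
The trace of this matrix is $2(1+3a_1+3|a|^2)$, and the trace of its square is $2(1+3a_1+3|a|^2)^2$. Thus the singular values of $J_0$ satisfy $(\sum s_i^2)^2=2\sum s_i^4$, which means $s_1=s_2+s_3$ by Heron's formula. The matrix $J-J_0$ has rank at most one and norm $(n-3)\kappa|y|$. By Mirsky's inequality, the sum of the absolute changes of the singular values does not exceed the trace norm of a perturbation. Hence $s_1(J)\le s_2(J)+s_3(J)+(n-3)\kappa|y|$. The last two columns of $J$ also show that $\kappa|y|\le\sum s_i(J)$. The claim follows.

Let $Z$ be a standard Gaussian vector, $H=\nabla^2w(x+Z)$ and $b\in\R$. Integration by parts gives
\begin{gather*}
\mathbb E\,H(e_1,Z)=\partial_1f,\qquad\mathbb E\,H(Z,Z)=\Delta f+f,\\
\mathbb E\,H(e_2,R_{12}Z)=0,\qquad\mathbb E\,H(R_{ij}Z,R_{ij}Z)=\partial_i^2W+\partial_j^2W .
\end{gather*}
Therefore $0\le\mathbb E\tr(M(bZ)H)=f_\Pi+2b\,\partial_1f+b^2\big(\Delta f+(1+\kappa)f\big)$ for all $b$. It remains to note that $1+\kappa\le3/2$.
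\end{proof}

Let $A\in[1,\sqrt\tau]$ be a parameter; it will eventually be a power of $\ell$. By Lemma~\ref{LemHarnack}, $t^{3/4}f$ is non-decreasing in $t$, and $\partial_t(tf)\ge f/4$. Hence the equation $tf(x,t)=A$ has a unique solution $t=r(x)^2$, which is smooth. From $f\ge c\tau$ and $f(x,1)\le C\tau$ we obtain $c\tau^{-2}\le r\le C\tau^{-1/4}$. Define
\begin{equation*}
\phi(x)=W(x,r^2)-A\log r^2,\qquad\bH(x)=(\nabla^2W)(x,r^2),\qquad\Lambda=\tr\bH=A/r^2 .
\end{equation*}
From now on, $\lambda_i(x)$ and $\mu(x)$ refer to the matrix $\bH(x)\in\Gamma$.

\begin{prop}\label{PropPhi}
The following holds uniformly in $A$.

\textit{(i)} $|\phi-\tau|x|^2|\le\tau/30$ in $B_2$, and $\nabla\phi(x)=(\nabla W)(x,r^2)$.

\textit{(ii)} $\nabla^2\phi\le\bH$, and $\tr_\Pi\nabla^2\phi\ge c\ell^{-1}\tr_\Pi\bH$ for all $\Pi$.

\textit{(iii)} $|\nabla^lr|\lap r^{1-l}$ for $1\le l\le4$, and $|\nabla^l\phi|\lap\Lambda r^{2-l}$ for $2\le l\le5$.

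\textit{(iv)} In each ball $B(x,10\ell^{-2}r(x))$ the functions $r$, $\Lambda$, $\mu$ and $\tr_\Pi\bH$ vary by at most a factor of $2$.
\end{prop}

\begin{proof}
The integral of $\tr_\Pi\nabla^2w$ over any unit ball is at most $C\tau$. We differentiate the heat kernel and split the convolution at $|x-y|^2=C\ell t$. The outer part is less than $1\le f_\Pi$, and so
\begin{equation}\label{HeatDer}
|\nabla^lf_\Pi|\le C_l(\ell/t)^{l/2}f_\Pi,\qquad\tau^{-5}\le t\le1 .
\end{equation}
The same is true for $f$. The function $W-A\log t$ is stationary in $t$ at $t=r^2$. This gives the formula for $\nabla\phi$, and then
\begin{equation*}
\nabla(r^2)=-\frac{\nabla f}{\Delta f+f/t},\qquad\nabla^2\phi=\bH-\frac{\nabla f\otimes\nabla f}{\Delta f+f/t},\qquad t=r^2 .
\end{equation*}
The denominator lies between $f/(4t)$ and $C\ell f/t$, so (ii) follows from Lemma~\ref{LemHarnack}. The entries of $\nabla^2W$ are linear combinations of the functions $f_\Pi$, and $\partial_t$ acts as $\Delta$. Hence (iii) follows from \eqref{HeatDer} by differentiating the last two formulas. In particular, $|\nabla\log r|\le C\ell^{1/2}/r$ and $|\nabla\log\tr_\Pi\bH|\le C\ell^{3/2}/r$, which implies (iv). The bound in (i) follows from Lemma~\ref{LemRough}, since $r=o(1)$ and $A|\log r|=o(\tau)$.
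\end{proof}

\section{The Carleman estimate and the three-ball inequality}\label{SecCarl}

We call a function $\varphi\in C^\infty(\R^n)$ \emph{admissible} if
\begin{equation*}
|\nabla^2(\varphi-\phi)|\le\ell^{-2}\mu,\qquad|\nabla^l(\varphi-\phi)|\le\Lambda r^{2-l},\quad l=1,3,4 .
\end{equation*}
For such a function we write $k=\nabla\varphi$, $H=\nabla^2\varphi$, $K=(|k|^2+\Lambda)^{1/2}$ and $P=e^\varphi\Delta e^{-\varphi}$. By Proposition~\ref{PropPhi},
\begin{equation}\label{Adm}
H\le\bH+\mu I,\qquad\tr_\Pi H\ge c\ell^{-1}\tr_\Pi\bH,\qquad|\nabla^lH|\lap\Lambda r^{-l},\quad l\le2 .
\end{equation}

In view of Proposition~\ref{PropPhi}(iv), we can cover $\overline B_2$ by finitely many balls $Q_j=B(x_j,\ell^{-2}r(x_j))$, $x_j\in\overline B_2$, so that the balls $3Q_j$ have bounded overlap. Take $\chi_j\in C_0^\infty(3Q_j)$ with $0\le\chi_j\le1$, $\chi_j=1$ in $2Q_j$ and $|\nabla^l\chi_j|\lap r^{-l}$ for $l\le4$. We put $N_j=N(\bH(x_j))$, $\Lambda_j=\Lambda(x_j)$ and $\mu_j=\mu(x_j)$. For a real function $v\in C_0^\infty(B_2)$ we set
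\begin{equation*}
\cG(v)=\sum_j\int\chi_j^2\big(N_j(\nabla v,\nabla v)+N_j(k,k)v^2\big),\qquad\cE(v)=\cG(v)+\int\Lambda^2v^2 .
\end{equation*}

\begin{lem}\label{LemComm}
There is a power $A_0$ of $\ell$ such that for $A\ge A_0$ and all admissible $\varphi$
\begin{equation*}
\cE(v)\lap\|Pv\|^2+\int_{Z_\varphi}\Lambda^2v^2,\qquad Z_\varphi=\{x\in B_2\colon\mu\ge\Lambda/A_0,\ |k|^2\le A_0\Lambda\}.
\end{equation*}
\end{lem}

\begin{proof}
All constants in this proof are independent of $A$. We have $P=P_s+P_a$ with $P_s=\Delta+|k|^2$ and $P_a=-2k\cdot\nabla-\Delta\varphi$. The usual commutator identity reads
\begin{equation}\label{Comm}
\|Pv\|^2=\|P_sv\|^2+\|P_av\|^2+4\int\big(H(\nabla v,\nabla v)+H(k,k)v^2\big)-\int(\Delta^2\varphi)v^2 .
\end{equation}
Put $R=H-\ell^{-2}\sum\chi_j^2N_j$. This matrix is $2$-convex by \eqref{Adm}, Lemma~\ref{LemCone}(ii) and Proposition~\ref{PropPhi}(iv). Its second eigenvalue is at most $\lambda_2+\mu\le C\sqrt{\mu\Lambda}$, by Lemma~\ref{LemCone}(i). Hence its two lowest eigenvalues are bounded in absolute value in $B_2$ by the function
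\begin{equation*}
m=C\sum_j\chi_j^2\big(\sqrt{\mu_j\Lambda_j}+A^{-1/2}\Lambda_j\big).
\end{equation*}
In $B_2$ this function is comparable to $\sqrt{\mu\Lambda}+A^{-1/2}\Lambda$, and $|\nabla^lm|\lap mr^{-l}$ for $l\le2$. In particular, $m\le C\Lambda$, $r^{-2}\le Cm$ and $|\Delta^2\varphi|\lap m\Lambda$.

We first bound the contribution of $R$ to \eqref{Comm} from below. Let $\Theta$ be a smooth non-decreasing function such that $\Theta(t)=t$ in $[-1,1]$, $\Theta(t)\le t$ for $t\ge1$, and $\Theta'$ has compact support. The matrix $S=m\,\Theta(R/m)$ is $2$-convex, $S\le R$ and $|S|\le Cm$. For $l=1,2$ we have $|\nabla^l(R/m)|\lap A^{1/2}r^{-l}\le\Lambda^{l/2}$, and therefore $|\nabla^lS|\lap m\Lambda^{l/2}$. For any vector $q$ the $2$-convexity gives
\begin{equation*}
|k|^2S(q,q)+|q|^2S(k,k)-2(k\cdot q)S(k,q)\ge0 .
\end{equation*}
Taking $q=\nabla v$ and $\beta=S(k,k)/K^2$, we find
\begin{multline}\label{Point}
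R(\nabla v,\nabla v)+R(k,k)v^2\ge-\beta\big(|\nabla v|^2-|k|^2v^2\big)\\
-Cm\big(\Lambda v^2+K^{-1}|k\cdot\nabla v|\,|\nabla v|+\Lambda K^{-2}|\nabla v|^2\big).
\end{multline}
For every smooth function $b$,
\begin{equation*}
\int b\,\big(|\nabla v|^2-|k|^2v^2\big)=\int\big(\tfrac12v^2\Delta b-b\,vP_sv\big).
\end{equation*}
We use this identity with $b=\beta$ and with $b=m\Lambda K^{-2}$. In both cases $|b|\le Cm$ and $|\Delta b|\lap m\Lambda$, because $|\nabla^lk|+|\nabla^lK|\lap K\Lambda^{l/2}$ for $l=1,2$. Since $|k\cdot\nabla v|\le|P_av|+C\Lambda|v|$, the Cauchy inequality shows that the integral of the right-hand side of \eqref{Point} is at least
\begin{equation*}
-\tfrac14\|P_sv\|^2-\tfrac14\|P_av\|^2-\ell^C\int m\Lambda v^2 .
\end{equation*}
Now \eqref{Comm} yields
\begin{equation}\label{Gbound}
\cG(v)\lap\|Pv\|^2+\int m\Lambda v^2 .
\end{equation}

Next, let $e$ be a unit eigenvector of $\bH(x_j)$ with the largest eigenvalue. Then $N_j\ge n^{-1}\Lambda_j\,e\otimes e$. Given $x\in3Q_j\cap B_2$, choose a unit vector $e'\perp e$ with $\bH(x)(e',e')\le\lambda_2(x)$, and let $\Pi$ be spanned by $e$ and $e'$. We have $\tr_\Pi\bH(x)\ge c\tr_\Pi N_j\ge c\Lambda$, so \eqref{Adm} gives
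\begin{equation*}
H(e,e)=\tr_\Pi H-H(e',e')\ge c\ell^{-1}\Lambda-Cm .
\end{equation*}
Since $H(e,e)=\partial_e(k\cdot e)$, integration by parts shows that
\begin{equation*}
\int\chi_j^2H(e,e)v^2\le\int\chi_j^2\big(|\partial_ev|^2+2(k\cdot e)^2v^2\big)+\int|\nabla\chi_j|^2v^2 .
\end{equation*}
We multiply by $\Lambda_j$, sum over $j$ and recall \eqref{Gbound}. This gives
\begin{equation*}
\cE(v)\le\ell^{C_1}\Big(\|Pv\|^2+\int m\Lambda v^2\Big).
\end{equation*}
Set $A_0=\ell^{2C_1+2}$. Outside $Z_\varphi$ we have $m\Lambda\le CA_0^{-1/2}(\Lambda^2+\mu|k|^2)$. As $\cE(v)\ge c\int(\Lambda^2+\mu|k|^2)v^2$, the integral over the complement of $Z_\varphi$ is absorbed by the left-hand side.
\end{proof}

The Hessian equation enters through the following embedding.

\begin{lem}\label{LemSob}
If $\varphi$ is admissible, then $\|Vv\|^2\le(A\ell)^C\big(\|Pv\|^2+\cE(v)\big)$.
\end{lem}

\begin{proof}
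In this proof the sign $\lap$ allows a factor $(A\ell)^C$. Fix a ball $Q=Q_j$, and let $r$, $\Lambda$, $\mu$, $\lambda_i$, $K$, $N$ stand for the values at $x_j$. Put $k_0=k(x_j)$ and $g^2=\Lambda^2+N(k_0,k_0)$, so that $\sqrt\mu\,K\le g\le C\sqrt\Lambda\,K$. By the bounded overlap it suffices to prove that $\|Vv\|_Q\lap E$, where
\begin{equation*}
E^2=\int_{2Q}\big(|Pv|^2+\Lambda^2v^2+N(k,k)v^2+N(\nabla v,\nabla v)\big).
\end{equation*}

In $2Q$ we have $|k-k_0|\lap\sqrt\Lambda$, and hence $\|v\|_{2Q}\lap E/g$. The Caccioppoli inequality gives $\|\nabla v\|_{\frac32Q}\lap K\|v\|_{2Q}+K^{-1}\|Pv\|_{2Q}\lap KE/g$. Let $v_0$ be the product of $v$ and a standard cut-off function that equals $1$ in $Q$ and is supported in $\frac32Q$. For the operator $P_0=\Delta-2k_0\cdot\nabla+|k_0|^2$ we then have $\|P_0v_0\|\lap K\sqrt\Lambda\,E/g$. Also $\|N^{1/2}\nabla v_0\|\lap E$. Thus
\begin{equation*}
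\|a\hat v_0\|\lap E,\qquad a(\xi)=g+N(\xi,\xi)^{1/2}+\frac{g}{K\sqrt\Lambda}\,\big||\xi|^2-|k_0|^2+2ik_0\cdot\xi\big| .
\end{equation*}
Since $p\ge2$, the H\"older and Hausdorff--Young inequalities yield
\begin{equation}\label{HY}
\|Vv\|_Q\le\|V\|_{L^p(Q)}\|v_0\|_{L^{2p/(p-2)}}\lap\|V\|_{L^p(Q)}\|1/a\|_{L^p}\,E .
\end{equation}

Let us estimate the measure of $\Sigma_t=\{a\le t\}$ for $t\ge g$. Put $h=t\sqrt\Lambda/g\ge\sqrt\Lambda$ and $G_t=\prod_{i\ge3}(t\lambda_i^{-1/2})$. In the eigenbasis of $\bH(x_j)$, the points of $\Sigma_t$ satisfy
\begin{equation}\label{Box}
|\xi|^2\le K^2+Kh,\qquad|\xi_i|\le t\lambda_i^{-1/2},\quad i\ge3 .
\end{equation}
If $h\ge K/2$, this gives $|\Sigma_t|\le CKhG_t$. Suppose that $h<K/2$, so that $|k_0|\ge K/2$. For $\xi\in\Sigma_t$ the component along $k_0$ is $O(h)$, and the orthogonal component has length $|k_0|+O(h)$. Hence the sets $s_1\Sigma_t+s_2k_0$ are disjoint when $(s_1,s_2)$ runs over a $Ch/K$-separated subset of $[1,2]^2$. The vector $k_0$ also satisfies \eqref{Box}, because $N(k_0,k_0)\le t^2$. So all these sets lie in the fourfold dilation of the convex set \eqref{Box}, and $|\Sigma_t|\le Ch^2G_t$. In both cases, using $g\ge\sqrt\mu\,K$, $\mu\le\Lambda$ and $\lambda_i\le\Lambda$, we obtain
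\begin{equation*}
|\Sigma_t|\le CK^{1-\theta}h^{1+\theta}G_t\le CDt^p,\qquad D=\frac{\Lambda^{n/2}}{K^{2\theta}\mu\lambda_3\cdots\lambda_n}.
\end{equation*}
The numbers $\mu$, $\Lambda$, $K$, $g$ lie between $1$ and $\tau^C$. Therefore $D\ge\tau^{-C}$, and \eqref{Box} gives $|\Sigma_t|\le\tau^Ct^{n/2}$. Since $p>n/2$, it follows that
\begin{equation*}
\|1/a\|_{L^p}^p=p\int_g^\infty t^{-p-1}|\Sigma_t|\,dt\le C\ell D .
\end{equation*}

It remains to show that $D\int_QV^p\lap1$. Consider the Gaussian measure given by the heat kernel with centre $x_j$ at time $r^2$. With respect to it, $\nabla w$ has mean $\nabla\phi(x_j)$, and $|\nabla^2w|$ has mean at most $\Lambda$. By the Gaussian Poincar\'e inequality in $L^1$, the mean of $|\nabla w-\nabla\phi(x_j)|$ is at most $Cr\Lambda$. The Gaussian density exceeds $cr^{-n}$ in $B(x_j,2r)$, and $\delta\le r$. Hence $|\nabla w*\eta_\delta|\le|\nabla\phi(x_j)|+Cr\Lambda\lap K$ on at least half of $B(x_j,r)$. On this half, \eqref{Fbelow} and \eqref{Rough} give $K^{-2\theta}r^{-n}\int_QV^p\lap\sigma(\nabla^2w)$. By the concavity of $\sigma^{1/(n-1)}$ and Lemma~\ref{LemCone}(i),
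\begin{equation*}
K^{-2\theta}r^{-n}\int_QV^p\lap\sigma(\bH(x_j))\le C\mu\lambda_3\cdots\lambda_n .
\end{equation*}
As $\Lambda=A/r^2$, this is the required bound, and \eqref{HY} completes the proof.
\end{proof}

The error in Lemma~\ref{LemComm} is located where $\nabla\varphi$ is small. We remove it by adding the estimates for several weights, a device used by Burq \cite{Bu}.

\begin{prop}\label{PropCarl}
Under condition \eqref{Vsmall} there is a smooth function $\Phi$ such that $|\Phi-\tau|x|^2|\le\tau/20$ in $B_2$ and
\begin{equation*}
\|Ve^\Phi u\|\le\ell^{C_2}\|e^\Phi\Delta u\|\qquad\text{for all }u\in H^2_0(B_2).
\end{equation*}
\end{prop}

\begin{proof}
Let $Z=\{x\in B_2\colon\mu\ge\Lambda/A_0,\ |\nabla\phi|\le\Lambda r\}$. With the product taken over the balls $Q_j$ that meet $Z$, we define
\begin{equation*}
s=A^{-1/4}r\Big(1-\prod(1-\chi_j)\Big),\qquad\varphi_e(x)=\phi(x+s(x)e),
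\end{equation*}
where $e$ is one of the four coordinate vectors $\pm e_1,\pm e_2$. We take for $A$ a sufficiently large power of $\ell$. On the support of $s$ we have $\mu\ge c\Lambda/A_0$ and $|\nabla\phi|\le C\Lambda r$. Proposition~\ref{PropPhi} gives there $|\nabla^l(\varphi_e-\phi)|\le\ell^CA^{-1/4}\Lambda r^{2-l}$ for $0\le l\le4$, with $C$ independent of $A$. Hence the functions $\varphi_e$ are admissible.

Let $x\in Z_{\varphi_e}$. Then $|\nabla\phi(x)|\le(\sqrt{A_0/A}+\ell^CA^{-1/4})\Lambda r$, so $x\in Z$ and $s(x)=A^{-1/4}r$. Since $|\nabla s|\le1/2$, at the point $y=x+se$ we have $|\nabla\phi(y)|\le2\sqrt{A_0\Lambda}$. Let $\pm e'$ be the two of our vectors that are orthogonal to $e$, and let $\Pi$ be the plane of $e_1$ and $e_2$. Taylor's formula at $y$ and Proposition~\ref{PropPhi} give
\begin{align*}
\tfrac12\big(\varphi_{e'}(x)+\varphi_{-e'}(x)\big)-\varphi_e(x)&\ge\tfrac12s^2\tr_\Pi\nabla^2\phi(y)-s|\nabla\phi(y)|-\ell^Cs^3\Lambda/r\\
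&\ge cA^{1/2}(\ell A_0)^{-1}-\big(2A_0^{1/2}+\ell^C\big)A^{1/4}\ge\ell .
\end{align*}
Define $\Phi$ by $e^{2\Phi}=\sum_ee^{2\varphi_e}$. We have shown that $e^{2\varphi_e}\le\tau^{-2}e^{2\Phi}$ in $Z_{\varphi_e}$. We now apply Lemmas~\ref{LemComm} and \ref{LemSob} to $v=e^{\varphi_e}u$ and add the four inequalities:
\begin{equation*}
\int(V^2+\Lambda^2)e^{2\Phi}u^2\lap\int e^{2\Phi}|\Delta u|^2+\tau^{-2}\int\Lambda^2e^{2\Phi}u^2 .
\end{equation*}
The last term is absorbed. Finally, $|\Phi-\phi|\lap1$.
\end{proof}

The weight does not depend on $u$, so the estimate extends to vector-valued functions by summation over the components.

\begin{thm}\label{ThmTB}
Let $n\ge3$, $n-1\le p\le n$ and $\gamma=p/(2p-n+1)$. Suppose that $u\in H^2(B_4)$ takes values in a finite-dimensional Hilbert space and satisfies $|\Delta u|\le V|u|$, where $\|V\|_{L^p(B_4)}\le M$ and $M\ge3$. Then
\begin{equation*}
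\|u\|_{B_2}\le\exp\big(CM^\gamma\log^CM\big)\,\|u\|_{B_1}^\alpha\|u\|_{B_4}^{1-\alpha},
\end{equation*}
where $\alpha=1/150$ and $C$ depends on $n$ and $p$ only.
\end{thm}

\begin{proof}
The Kelvin transform $\tilde u(x)=|x|^{2-n}u(x/|x|^2)$ satisfies $|\Delta\tilde u|\le\tilde V|\tilde u|$ in the shell $1/4<|x|<2$, with $\|\tilde V\|_{L^p}\le CM$. We extend $\tilde V$ by zero. Since $p+\theta=p/\gamma$, the function $2\ell^{C_2}(\tilde V+1_{B_2})$ satisfies \eqref{Vsmall} for all $\tau\ge\tau_*=CM^\gamma\log^CM$. Let $\chi$ be a cut-off function supported in $3/10<|x|<2$ and equal to $1$ for $1/3\le|x|\le3/2$. Proposition~\ref{PropCarl}, applied to $\chi\tilde u$, gives $\|e^\Phi\chi\tilde u\|\le\|e^\Phi[\Delta,\chi]\tilde u\|$.

As $p>n/2$, the Caccioppoli inequality holds for $u$ with the constant $CM^C$. The bounds for $\Phi$ therefore lead to
\begin{equation*}
\|u\|_{B_2}\le CM^C\big(e^{4\tau}\|u\|_{B_1}+e^{-\tau/30}\|u\|_{B_4}\big),\qquad\tau\ge\tau_* .
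\end{equation*}
We take $\tau=\tau_*+\frac15\log(\|u\|_{B_4}/\|u\|_{B_1})$, or let $\tau\to\infty$ if $\|u\|_{B_1}=0$.
\end{proof}

\section{Null controllability in the case $p>n-1$}\label{SecPos}

Suppose that $n-1<p\le n$, so that $3/4\le\gamma<1$. We assume that one of the following conditions holds:
\begin{itemize}
\item[\textit{(a)}] $\Omega$ is a ball or a rectangular box;
\item[\textit{(b)}] $\partial\Omega$ is smooth and $\rho$ is bounded in a neighbourhood of $\partial\Omega$.
\end{itemize}
Constants may now depend on $\Omega$, $\omega$, $\rho$ and the exponents. Let $E_\lambda$ be the span of the eigenfunctions of $\cL$ with eigenvalues not exceeding $\lambda$. The eigenfunctions are bounded, because $p>n/2$, and so they belong to $H^2(\Omega)$.

\begin{lem}\label{LemLow}
If $\gamma<\gamma_1<1$, then
\begin{equation*}
\|f\|_\rho^2\le e^{C\lambda^{\gamma_1}}\int_0^{1/\lambda}\|e^{-t\cL}f\|_\omega^2\,dt,\qquad f\in E_\lambda,\quad\lambda\ge1 .
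\end{equation*}
\end{lem}

\begin{proof}
Let $\|f\|_\rho=1$, and put $\Theta=\lambda^{(\gamma+\gamma_1)/2}$. The functions $u_j=(2\lambda)^{-j}\cL^jf$ solve the system
\begin{equation*}
-\Delta u_j=2\lambda\rho\,u_{j+1},\qquad j=0,1,2,\dots
\end{equation*}
The sequence $U=(u_j)$ takes values in a finite-dimensional space of square summable sequences, spanned by geometric progressions, and $|\Delta U|\le2\lambda\rho|U|$. We claim that
\begin{equation}\label{Uobs}
\|U\|_\Omega\le e^{C\Theta}\|U\|_\omega .
\end{equation}
Applying Theorem~\ref{ThmTB} along chains of balls, we get for each $\Omega'\Subset\Omega$
\begin{equation}\label{Chain}
\|U\|_{\Omega'}\le e^{C\Theta}\|U\|_\omega^{\alpha'}\|U\|_\Omega^{1-\alpha'}
\end{equation}
with some $\alpha'>0$. In case (a) we first extend $U$ to a neighbourhood of $\overline\Omega$ by odd reflections, using the Kelvin transform for a ball. The $L^2$-norm of $U$ and the $L^p$-norm of the potential grow by a bounded factor. So \eqref{Chain} holds with $\Omega'=\Omega$, and \eqref{Uobs} follows.

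In case (b) we use the classical global Carleman estimate \cite{FI} (see also \cite[Th.~1.1]{DET}). For every ball $\omega_0\Subset\Omega$ there is $\psi\in C^\infty(\overline\Omega)$ such that $s^{3/2}\|e^{s\psi}v\|_\Omega\le C\|e^{s\psi}\Delta v\|_\Omega$ for all large $s$ and all $v\in H^2\cap H_0^1(\Omega)$ vanishing in $\omega_0$. Let $\chi$ be a smooth function that equals $1$ near $\partial\Omega$ and is supported in a thin boundary layer where $\rho$ is bounded. We take $v=\chi U$ and $s=C\lambda^{2/3}$, and absorb the term with the potential. Together with the Caccioppoli inequality, this gives $\|U\|_\Omega\le e^{C\lambda^{2/3}}\|U\|_{\Omega'}$ for a fixed $\Omega'\Subset\Omega$. Now \eqref{Uobs} follows from \eqref{Chain}.

We have $\|u_j\|_\Omega\le C\|\nabla u_j\|_\Omega\le C2^{-j}\sqrt\lambda$. On the other hand, the H\"older and Gagliardo--Nirenberg inequalities give $\|U\|_\Omega\ge\|f\|_\Omega\ge c\lambda^{-C}$. In view of \eqref{Uobs}, there is an index $j\le C\Theta$ such that
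\begin{equation}\label{Onej}
\|u_j\|_\omega\ge e^{-C\Theta}.
\end{equation}
Consider the entire function $G(\zeta)=\int_0^\zeta e^{-t\cL/\lambda}f\,dt$ with values in $L^2(\omega)$. It is bounded by $C\sqrt\lambda$ for $|\zeta|\le3$. On $[0,1]$ it is bounded by $I=(\lambda\int_0^{1/\lambda}\|e^{-t\cL}f\|_\omega^2\,dt)^{1/2}$. By the two-constants theorem, $\|G(\zeta)\|_\omega\le C\sqrt\lambda\,I^{c}$ for $|\zeta|\le2$. Cauchy's estimate yields
\begin{equation*}
\|u_j\|_\omega\le\|G^{(j+1)}(0)\|_\omega\le C(j+1)!\,\sqrt\lambda\,I^{c}.
\end{equation*}
Since $(j+1)!\le e^{C\lambda^{\gamma_1}}$, comparison with \eqref{Onej} proves the lemma.
\end{proof}

\begin{thm}\label{ThmPos}
Let $n\ge3$ and $n-1<p\le n$. Suppose that $\rho\in L^p(\Omega)$ is positive almost everywhere and that (a) or (b) holds. Then \eqref{Heat} is null controllable in every time $T>0$ from every non-empty open set $\omega\subset\Omega$. Moreover, for each $\beta>p/(p-n+1)$ there is a constant $C$ such that
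\begin{equation*}
\cC(T)\le\exp(CT^{-\beta}),\qquad0<T\le1 .
\end{equation*}
\end{thm}

\begin{proof}
We use Miller's form \cite{Mi} of the Lebeau--Robbiano argument. Since $\gamma/(1-\gamma)=p/(p-n+1)$, we can write $\beta=\gamma_1/(1-\gamma_1)$ with $\gamma<\gamma_1<1$. Let $y(t)=e^{-t\cL}f$, $0<t\le1$ and $\lambda\ge2/t$. The component $y_\perp$ of $y$ orthogonal to $E_\lambda$ satisfies
\begin{equation*}
\|y_\perp(2t)\|_\rho^2+2\int_{3t/2}^{2t}\|\nabla y_\perp\|_\Omega^2\,ds\le e^{-\lambda t}\|y(t)\|_\rho^2 .
\end{equation*}
Applying Lemma~\ref{LemLow} to $(y-y_\perp)(3t/2)$, we obtain
\begin{equation*}
e^{-C_3\lambda^{\gamma_1}}\|y(2t)\|_\rho^2\le\int_t^{2t}\|y\|_\omega^2\,ds+e^{-\lambda t}\|y(t)\|_\rho^2
\end{equation*}
with some $C_3\ge2$. Put $b=2^\beta C_3$, $\lambda=(b/t)^{1+\beta}$ and $\Psi(t)=\exp(-b^{1+\beta}t^{-\beta})$. The last inequality becomes
\begin{equation*}
\Psi(2t)\|y(2t)\|_\rho^2-\Psi(t)\|y(t)\|_\rho^2\le\int_t^{2t}\|y\|_\omega^2\,ds .
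\end{equation*}
Summation over $t=2^{-i}T$, $i\ge1$, gives \eqref{Obs} with $\cC(T)^2\le1/\Psi(T)$. Controllability for $T>1$ follows at once.
\end{proof}

Since $\Omega$ is bounded, the theorem applies to densities in $L^p$ with $p>n$ as well, and in particular to all bounded measurable positive densities.

\section{Masses concentrated near a circle: the case $p<n-1$ and optimality of the exponents}\label{SecRing}

We use the cylindrical coordinates $x=(r\cos\vartheta,r\sin\vartheta,z)$, $z\in\R^{n-2}$. Fix $0<r_0<R$, and let $d(x)$ be the distance to the circle $\{r=r_0,\ z=0\}$. The examples below come from eigenvibrations localized near this circle. For plane membranes, a density of order $\eps^{-2}$ in the $\eps$-neighbourhood of a closed curve was studied by means of quasimodes in \cite{G}. The same scaling, with $\eps=1/m$, appears in Corollary~\ref{CorOpt}.

\begin{lem}\label{LemRing}
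Let $0<3\delta<\min(r_0,R-r_0)$, and let $m$ be a large integer. Suppose that either $\rho=d^{-a}$ with $0<a<2(n-1)/n$, or $\rho$ is the indicator of $\{d<1/m\}$ and $a=0$. Then there exist $0<\lambda\le Cm^{2-a}$ and $u\in H^1_0(B_R)$ such that $-\Delta u=\lambda\rho u$ in $B_R$ and
\begin{equation*}
\int\rho|u|^2=1,\qquad\|u\|_{B_R}\le C,\qquad\|u\|_{H^1(B_R\cap\{d>2\delta\})}\le e^{-cm}.
\end{equation*}
\end{lem}

\begin{proof}
Note that $d^{-a}\in L^p_{\rm loc}$ exactly when $ap<n-1$. So $\rho\in L^p(B_R)$ for some $p>n/2$. We minimize $\int|\nabla u|^2$ over functions of the form $e^{im\vartheta}U(r,z)$ in $H^1_0(B_R)$ with $\int\rho|u|^2=1$. By the rotational symmetry the minimizer solves the equation, $\lambda$ being the minimum. The trial function $e^{im\vartheta}(1-md)_+$ shows that $\lambda\le Cm^{2-a}$. All functions of the above form satisfy $|\nabla u|\ge m|u|/R$, whence $\|u\|_{B_R}\le C$.

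For $\psi=\frac m{2R}\min\{(d-\delta)_+,\delta\}$ we have Agmon's identity
\begin{equation*}
\int|\nabla(e^\psi u)|^2=\int(\lambda\rho+|\nabla\psi|^2)e^{2\psi}|u|^2 .
\end{equation*}
In the set $\{d\ge\delta\}$ the factor $\lambda\rho+|\nabla\psi|^2$ is at most $m^2/(2R^2)$, and elsewhere $\psi=0$. Hence $\int|\nabla(e^\psi u)|^2\le2\lambda$, which gives the last bound.
\end{proof}

\begin{cor}\label{CorOpt}
The exponent $\gamma$ in Theorem~\ref{ThmTB} cannot be decreased, whatever $\alpha\in(0,1)$ is chosen. This is so even for scalar equations with real potentials.
\end{cor}

\begin{proof}
Use Lemma~\ref{LemRing} with $R=4$, $r_0=3/2$, $\delta=1/8$ and $a=0$. Then $\|u\|_{B_2}\ge1$, $\|u\|_{B_4}\le C$ and $\|u\|_{B_1}\le e^{-cm}$, whereas $\|\lambda\rho\|_{L^p}\le Cm^{2-(n-1)/p}=Cm^{1/\gamma}$.
\end{proof}

The three regimes in the next theorem resemble those of the Grushin equation \cite{BCG}. Its geometric hypothesis can be met by a translation whenever $\overline\omega\ne\overline\Omega$.

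\begin{thm}\label{ThmRing}
Suppose that $\overline B_R\subset\Omega\setminus\overline\omega$ and $\rho=d^{-a}$, where $0<a<2(n-1)/n$.

\textit{(i)} If $a<1$, then $\cC(T)\ge\exp(cT^{-1/(1-a)})$ for small $T$.

\textit{(ii)} If $a=1$, then \eqref{Heat} is not null controllable in small time.

\textit{(iii)} If $a>1$, then \eqref{Heat} is not null controllable in any time.
\end{thm}

\begin{proof}
Let $\chi$ be a cut-off function supported in $\{d<3\delta\}$ and equal to $1$ in $\{d\le2\delta\}$. With $u$ from Lemma~\ref{LemRing}, the function $f=\chi u$ is a quasimode of $\cL$, namely $\|f\|_\rho\ge1/2$ and $\|(\cL-\lambda)f\|_\rho\le Ce^{-cm}$. By Duhamel's formula, $\|e^{-t\cL}f-e^{-\lambda t}f\|_\rho\le Cte^{-cm}$. Since $f=0$ in $\omega$ and $\rho$ is bounded below, \eqref{Obs} implies
\begin{equation*}
\exp\big(cm-CTm^{2-a}\big)\le C(1+T)^2(1+\cC(T))
\end{equation*}
for all large $m$. We let $m\to\infty$ in cases (ii) and (iii). In case (i) we take for $m$ the integer part of a small multiple of $T^{-1/(1-a)}$.
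\end{proof}

If $p<n-1$, then (iii) applies to a density in $L^p$, since $a$ can be taken close to $1$. If $p>n-1$ and $a\uparrow(n-1)/p$, then $1/(1-a)\to p/(p-n+1)$. So the bound for the cost in Theorem~\ref{ThmPos} is false for every $\beta<p/(p-n+1)$.

\section{Lack of null controllability in the case $p=n-1$}\label{SecEnd}

The density $d^{-1}$ just fails to belong to $L^{n-1}$. After a logarithmic correction a single eigenfunction no longer contradicts \eqref{Obs}, and we have to use a whole series of them. As in Koenig's work on the Grushin equation \cite{Ko}, we continue the eigenvalues analytically with respect to the angular frequency.

Let $s(r,z)$ be the distance from $(r,z)$ to $(1,0)$ in the hyperbolic metric $r^{-2}(dr^2+dz^2)$. We set
\begin{equation}\label{Torus}
\Omega=\{s<1/2\},\qquad\rho=\frac1{r^2s\,(\log(1/s))^{3/4}} .
\end{equation}
Then $\Omega$ is a smooth solid torus. The density is bounded below and is smooth outside the circle $s=0$. It belongs to $L^{n-1}(\Omega)$, since $\frac34(n-1)>1$.

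Put $\nu=(n-2)/2$. We look for solutions of $-\Delta u=\lambda\rho u$ in the form
\begin{equation}\label{Ansatz}
u=(r\sinh s)^{-\nu}\psi(ms)\,e^{im\vartheta},\qquad\lambda=b\,m(\log m)^{3/4}.
\end{equation}
If $\Delta_{\mathbb H}$ is the hyperbolic Laplacian in $(r,z)$, then $r^{\nu+2}\Delta r^{-\nu}=\Delta_{\mathbb H}+\nu^2+\partial_\vartheta^2$. The radial part of $\Delta_{\mathbb H}$ is $\partial_s^2+2\nu\coth s\,\partial_s$. Hence $\psi(\xi)$ must solve
\begin{equation}\label{ODE}
\psi''=(1+Q)\psi,\qquad Q=\frac{\nu(\nu-1)}{m^2\sinh^2(\xi/m)}-\frac{b\,g(\xi)}\xi,\qquad g=\frac{(\log m)^{3/4}}{(\log m-\log\xi)^{3/4}} .
\end{equation}
We consider this equation in the half-disc $\Re\xi>0$, $|\xi|<\frac34|m|$, with principal branches. The parameters are complex: $|b-2\nu|<1$, and $m$ lies in
\begin{equation*}
\cD=\{m\in\mathbb C\colon|m|>m_0,\ \Re m>|m|^{9/10}\},
\end{equation*}
where $m_0$ is large. Uniformly in the parameters, $Q=\nu(\nu-1)\xi^{-2}+O(|\xi|^{-1})$ for bounded $\xi$, and $|Q|\le C|\xi|^{-1/2}$ for $|\xi|\ge1$. Fix $\xi_0\ge1$ such that $|Q|\le1/4$ for $|\xi|\ge\xi_0$.

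Let $\psi$ be the solution of \eqref{ODE} for which $\xi^{-\nu}\psi\to1$ as $\xi\to0$. It is obtained from a Volterra equation and is holomorphic in $(\xi,b,m)$. The function $\xi^{-\nu}\psi$ and its derivative are uniformly bounded for $|\xi|\le\xi_0$. As $m\to\infty$, $\psi$ converges locally uniformly to the corresponding solution of the Coulomb equation
\begin{equation}\label{Coulomb}
\psi''=\big(1+\nu(\nu-1)\xi^{-2}-b\xi^{-1}\big)\psi .
\end{equation}

\begin{lem}\label{LemBranch}
There is a holomorphic function $b(m)$ in $\cD$ such that $b(m)\to2\nu$ as $m\to\infty$ and $\Im b(m)=O(\log^{-2}|m|)$. For $b=b(m)$ we have $\psi(m/2)=0$ and
\begin{equation}\label{PsiBound}
|s^{-\nu}\psi(ms)|\le\exp(C|m|^{3/4}),\qquad0<s\le1/2 .
\end{equation}
\end{lem}

\begin{proof}
For any solution of \eqref{ODE}, the functions $\psi_\pm=\psi\pm\psi'$ satisfy
\begin{equation}\label{System}
\psi_\pm'=\pm\psi_\pm\pm\tfrac12Q(\psi_++\psi_-).
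\end{equation}
Let $X$ be the ratio $\psi_+/\psi_-$ formed from a non-trivial solution vanishing at $m/2$. Then $X(m/2)=-1$ and $X'=2X+\frac12Q(1+X)^2$. We join $\xi_0$ to $m/2$ by the broken line with the vertex $\xi_1=|m|^{1/2}$. Its unit tangent $\mathbf t$ satisfies $\Re\mathbf t>|Q|$. This is clear on the first segment, and on the second one $\Re\mathbf t\ge c|m|^{-1/10}$ and $|Q|\le C|m|^{-1/4}$. At a point where $|X|=1$, the derivative of $\log|X|$ along the line is at least $2\Re\mathbf t-2|Q|>0$. Moving back from $m/2$, we conclude that $|X|\le1$ on the whole line. By \eqref{System}, this solution satisfies there
\begin{equation}\label{Decay}
|\psi_+(\xi)|\le|\psi_-(\xi)|\le|\psi_-(\xi_0)|\exp\Big(-\Re(\xi-\xi_0)+\int_{\xi_0}^\xi|Q|\,|d\xi|\Big).
\end{equation}

By the same inequality, every locally uniform limit of $X$ on $[\xi_0,\infty)$ as $m\to\infty$ corresponds to a decaying solution of \eqref{Coulomb}. Such a solution is a multiple of the Whittaker function $W_{b/2,\nu-1/2}(2\xi)$, so the limit is unique. For the regular solution $\psi$, the condition $\psi(m/2)=0$ is equivalent to the vanishing of the holomorphic function $\psi_+(\xi_0)-X(\xi_0)\psi_-(\xi_0)$ of $(b,m)$. This function converges locally uniformly in $b$ to a non-vanishing multiple of the Wronskian of $M_{b/2,\nu-1/2}$ and $W_{b/2,\nu-1/2}$. The Wronskian equals $-\Gamma(2\nu)/\Gamma(\nu-b/2)$, where $\Gamma$ now denotes Euler's function, and it has a simple zero at $b=2\nu$. The theorem of Hurwitz and the implicit function theorem give $b(m)$.

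Let $b=b(m)$, so that \eqref{Decay} applies to $\psi$. Then $|\psi_\pm(m/2)|\le\exp(-\Re m/2+C|m|^{3/4})$. We apply Gronwall's inequality to \eqref{System} along the ray $\xi=ms$, from $s=1/2$ down to $|\xi|=\xi_0$. This proves \eqref{PsiBound}; for $|ms|\le\xi_0$ the bound is obvious.

On $[\xi_0,\xi_1]$, inequality \eqref{Decay} gives $|\psi|+|\psi'|\le Ce^{-\xi/2}$. Multiplying \eqref{ODE} by $\overline\psi$ and taking the imaginary part, we get $\int_0^{\xi_1}|\psi|^2\Im Q\,d\xi=O(e^{-\xi_1})$. For $0<\xi\le\xi_1$,
\begin{equation*}
\Im Q=-\xi^{-1}(\Im b\,\Re g+\Re b\,\Im g)+O(|m|^{-2}),\qquad g=\Big(1-\frac{\log\xi}{\log m}\Big)^{-3/4}.
\end{equation*}
The expression in the last brackets has real part at least $1/2$, and $\Im(1/\log m)=O(\log^{-2}|m|)$. Hence $\Re g>0$ and $|\Im g|\le C|\log\xi|\log^{-2}|m|$. Moreover, $g\to1$ locally uniformly. It follows that $\Im b=O(\log^{-2}|m|)$.
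\end{proof}

\begin{thm}\label{ThmEnd}
Let $\Omega$ and $\rho\in L^{n-1}(\Omega)$ be given by \eqref{Torus}. If $\omega\subset\{|\vartheta|<\pi-\eps\}$ for some $\eps>0$, then \eqref{Heat} is not null controllable in any time.
\end{thm}

\begin{proof}
Let $u_m$ and $\lambda(m)$ be given by \eqref{Ansatz} with $b=b(m)$ and $|\vartheta|<\pi$. For integer $m$ the functions $u_m$ are Lipschitz and vanish on $\partial\Omega$, so they are mutually orthogonal eigenfunctions of $\cL$.

Put $m(\zeta)=\zeta/\log\zeta$ for $\Re\zeta\ge\zeta_0$, where $\zeta_0$ is large. By Lemma~\ref{LemBranch},
\begin{equation*}
\arg m=\Big(1-\frac{1+o(1)}{\log|\zeta|}\Big)\arg\zeta,\qquad\arg\lambda(m)=\Big(1-\frac{1+o(1)}{4\log|\zeta|}\Big)\arg\zeta+O(\log^{-2}|\zeta|).
\end{equation*}
Hence $m(\zeta)\in\cD$ and $\Re\lambda(m(\zeta))>0$. The inequality $\Re\lambda(m)>0$ also holds in the discs of radius $1/2$ centred at large integers.

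Fix an integer $m_1>m(\zeta_0)$, and suppose that a control $h$ steers $y_0=\overline{u_{m_1}}$ to zero in time $T$. Complex data are allowed, since the real and imaginary parts can be controlled separately. The function
\begin{equation*}
G(m)=\int_0^T\!\!\int_\omega h(t,x)\,e^{-\lambda(m)(T-t)}u_m(x)\,dx\,dt
\end{equation*}
is holomorphic in $\cD$. For integer $m$, testing \eqref{Heat} against $e^{-\lambda(m)(T-t)}u_m$ gives $G(m)=-e^{-\lambda(m)T}\int_\Omega\rho y_0u_m$. Thus $G(m_1)\ne0$, and $G$ vanishes at all other integers in $\cD$. Where $\Re\lambda(m)>0$, estimate \eqref{PsiBound} yields $|G(m)|\le C\exp(C|m|^{3/4}+(\pi-\eps)|\Im m|)$. Therefore
\begin{equation*}
G_1(m)=\frac{(m-m_1)\,G(m)}{\sin\pi m}\,\exp(-m^{4/5})
\end{equation*}
is holomorphic in $\cD$, $G_1(m_1)\ne0$, and $|G_1(m(\zeta))|\le Ce^{-\eps|\Im m(\zeta)|}$. Near the integers we have used the maximum principle.

So $G_1(m(\zeta))$ is a non-zero bounded holomorphic function in the half-plane $\Re\zeta\ge\zeta_0$, and its logarithmic integral over the boundary line converges. But $|\Im m(\zeta_0+i\eta)|\ge c|\eta|/\log|\eta|$ for large $|\eta|$, and hence
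\begin{equation*}
\int_{-\infty}^\infty\frac{\log|G_1(m(\zeta_0+i\eta))|}{1+\eta^2}\,d\eta=-\infty .
\end{equation*}
This contradiction proves the theorem.
\end{proof}

\end{document}
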